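\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs,enumitem}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathscr K}
\newcommand{\TT}{\mathscr T}
\newcommand{\Sub}{\mathscr S}
\newcommand{\conv}{\operatorname{conv}}

\title{Disconnected flip graphs in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $48$ points in general position in $\RR^4$ whose triangulations are not connected by geometric bistellar flips. Santos had found disconnected flip graphs in dimension five and, for points in general position, in dimension six. Our points lie close to the vertices of two concentric $24$-cells. Between these we place $24$ rings of simplices, each indexed by the quotient of a periodic arrangement, and we show that no flip can remove any of their simplices. Nested copies give exponentially many components in every dimension $d\geq 4$.
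\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\noindent\textbf{Keywords:} Triangulations, bistellar flips, $24$-cell, periodic arrangements

\noindent\textbf{MSC code:} 52B11, 52C40, 52B55

\section{Introduction}

\subsection{Problem, results and outline}
Can any two triangulations of a finite point set in $\RR^d$ be transformed into each other by flips? The answer is yes for $d=2$ and no for $d\geq 5$. Dimensions three and four are long-standing open cases \cite{S06,DRS}, and we know of no earlier solution to either. We settle dimension four, with points in general position. Dimension three remains open.

\begin{itemize}
\item In Section~\ref{sec:shield} we introduce {\bf shielded families} of simplices. If a triangulation contains such a family, then so does its whole component in the flip graph. Being shielded is stable under perturbation of the points.

\item In Section~\ref{sec:rings} we attach a {\bf ring} of eight simplices to each facet of the $24$-cell. Section~\ref{sec:check} shows that these $192$ simplices form a shielded family after a small twist. By symmetry only two simplices have to be examined, and this is done by hand.

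\item In Section~\ref{sec:main} we prove the {\bf main result} (Theorem~\ref{thm:main}): for all $d\geq4$ and $k\geq 1$ there are $48k+2(d-4)$ points in general position in $\RR^d$ whose flip graph has at least $2^k$ components. We deduce that the {\bf poset of proper subdivisions} of a point set in $\RR^4$ can be disconnected (Corollary~\ref{cor:baues}).
\end{itemize}

Section~\ref{sec:open} lists some open questions. The standard facts that we use are stated in the Appendix.

\subsection{Context of the construction}

\subsubsection{Flip graphs}
Flips connect all triangulations of a planar point set, by work of Lawson \cite{Law}. In every dimension they connect the regular triangulations \cite{GKZ}. Connectivity is also known for cyclic polytopes \cite{Ram}, for $d+4$ points in $\RR^d$ \cite{AS} and for the $4$-cube \cite{Pou}. The question in dimension three goes back to \cite{Joe,EPW}.

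Santos found the first disconnected flip graph, with $324$ points in dimension six \cite{S00}. He then gave examples with $50$ and $26$ points in dimension five \cite{S05}, and one with $17$ points in general position in dimension six \cite{S06}. Related negative results concern products of two simplices \cite{Liu} and mutations of oriented matroids \cite{GK}.

The closest earlier work is the $50$-point example of \cite{S05}. Santos orients the edges of the $24$-cell $Q$ so that each facet has a source, a sink and a directed equator. This orientation triangulates $\partial Q\times[0,1]$. Its rigidity comes from the fact that the prisms over the triangles of $Q$ are faces of the $5$-polytope $Q\times[0,1]$.

\begin{itemize}
\item We use Santos's orientation, but we realize $\partial Q\times[0,1]$ in $\RR^4$, as the shell between two concentric copies of $Q$. The prisms are then no longer protected by the convex hull. The new point is that a suitable part of the shell protects itself.
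\item To reach general position we twist the inner copy against the outer one, in the spirit of Sch\"onhardt's polyhedron \cite{Sch}.
\end{itemize}

\subsubsection{Staircases and periodic arrangements}\label{intro:periodic}
Consider a prism over a simplex, with vertices $v_1,\dots,v_m$ and $v_1',\dots,v_m'$. To a sign vector $X$ on $\{v_1,\dots,v_m\}$ associate the set
\begin{equation}\label{eq:cell}
[X]:=\{v'\mid X(v)\in\{+,0\}\}\cup\{v\mid X(v)\in\{0,-\}\}.
\end{equation}
If $X$ runs through the covectors of an arrangement of $m$ points on a line, the sets $[X]$ are the interior faces of a staircase triangulation. Its maximal simplices form a path, and the two ends of this path are exposed to flips with points outside the prism.

Delucchi and Knauer \cite{DK} extend affine oriented matroids to infinite ground sets and then take quotients by actions that model translations. The covector poset of a finite affine oriented matroid is a ball. A periodic one can have no boundary at all, and its quotient is then a torus.

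\begin{itemize}
\item Our rings resemble these quotients. Using \eqref{eq:cell} for a periodic arrangement and passing to the quotient gives a staircase without ends. This describes the part of the shell that can be shielded (Remark~\ref{rem:toric}). Only rank one appears, and our proofs do not depend on the theorems of \cite{DK}.
\end{itemize}

\section{Shielded families}\label{sec:shield}

We identify a $d$-simplex in $\RR^d$ with its set of $d+1$ vertices. Points carry labels, so that a family of simplices keeps its meaning when the points are moved slightly.

\begin{definition}
Let $\KK$ be a finite family of $d$-simplices and let $\sigma\in\KK$. A point $p\notin\sigma$ is \emph{blocked from $\sigma$} if there is $\tau\in\KK$ such that $\tau\not\subseteq\sigma\cup\{p\}$ and the interiors of $\conv\tau$ and $\conv(\sigma\cup\{p\})$ intersect.

Let $A$ be a finite set containing all vertices of $\KK$. We call $\KK$ \emph{shielded in $A$} if every $p\in A\setminus\sigma$ is blocked from $\sigma$, for every $\sigma\in\KK$.
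\end{definition}

\begin{remark}\label{rem:open}
If the interiors of two polytopes intersect, they still do after a small displacement of the vertices. Hence being blocked and being shielded are open conditions on the positions of the points.
\end{remark}

\begin{lemma}\label{lem:invariant}
Let $A$ be in general position and let $\KK$ be shielded in $A$. If a triangulation $\TT$ of $A$ contains $\KK$, then so does every triangulation in its component of the flip graph.
\end{lemma}
\begin{proof}
Suppose that a flip of $\TT$ removes some $\sigma\in\KK$. The flip is supported on $\sigma\cup\{p\}$ for some $p\in A\setminus\sigma$ (see \S\ref{app:flips}). So $\conv(\sigma\cup\{p\})$ is covered by simplices of $\TT$ with vertices in $\sigma\cup\{p\}$. The simplex $\tau$ that blocks $p$ from $\sigma$ belongs to $\TT$ and is not one of these. Yet its interior meets the interior of one of them, a contradiction.
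\end{proof}

\begin{lemma}\label{lem:negative}
Let $\sigma\in\KK$ and let $p$ have barycentric coordinates $(c_v)_{v\in\sigma}$. Let $N\subseteq\sigma$ be nonempty with $c_v<0$ for all $v\in N$. If some $\tau\in\KK$ satisfies $\sigma\setminus N\subseteq\tau$ and $\tau\not\subseteq\sigma\cup\{p\}$, then $p$ is blocked from $\sigma$.
\end{lemma}
\begin{proof}
Let $x$ be the barycenter of $\sigma\setminus N$. For small $\eta>0$ the identity
$$x=x+\eta\Big(p-\sum_{v\in\sigma}c_vv\Big)$$
writes $x$ as a convex combination of $\sigma\cup\{p\}$ in which all coefficients are positive. So $x$ is an interior point of $\conv(\sigma\cup\{p\})$. It also lies in $\conv\tau$, hence the two interiors meet.
\end{proof}

\section{The $24$-cell and its rings}\label{sec:rings}

\subsection{Arcs and symmetries}
Identify $\RR^4$ with $\CC^2$, and put $\langle u,v\rangle=\bar u_1v_1+\bar u_2v_2$. Let
$$
s=(1-i,0),\qquad t=(1+i,0),\qquad e_l=(1,i^l)\quad(l\in\ZZ),
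$$
and abbreviate $e=e_0$, $f=e_1$. The lattice $\Lambda=\ZZ[i]s+\ZZ[i]e$ is the root lattice $D_4$. Its vectors of squared length $2$ form the set
$$
V=\{(\pm1\pm i,0)\}\cup\{(0,\pm1\pm i)\}\cup\{(i^a,i^b)\mid a,b\in\ZZ\}.
$$
The polytope $Q=\conv V$ is the $24$-cell (see \S\ref{app:24}). One of its facets is the octahedron $O=\conv\{s,t,e_0,e_1,e_2,e_3\}$.

All Hermitian products on $\Lambda$ are divisible by $1+i$, and $|\langle u,v\rangle|\leq2$ for $u,v\in V$. So the endpoints of an edge of $Q$ satisfy $\langle u,v\rangle=1\pm i$.

\begin{definition}
An \emph{arc} $u\to v$ is an ordered pair in $V$ with $\langle u,v\rangle=1+i$.
\end{definition}

Each edge of $Q$ carries exactly one arc. The arcs of $O$ are $s\to e_l$, $e_l\to e_{l+1}$ and $e_l\to t$.

\begin{lemma}\label{lem:group}
The group $\Gamma$ of unitary maps preserving $\Lambda$ acts transitively on the arcs and on the facets of $Q$.
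\end{lemma}
\begin{proof}
Given an arc $u\to v$, the $\CC$-linear map with $s\mapsto u$ and $e\mapsto v$ is unitary. It sends $\Lambda$ onto a sublattice of the same covolume, so it lies in $\Gamma$. Thus $\Gamma$ acts simply transitively on the $96$ arcs. An element stabilizing $O$ fixes its center $(1,0)$, and hence is $\operatorname{diag}(1,i^l)$ for some $l$. So the orbit of $O$ consists of $96/4=24$ facets.
\end{proof}

\subsection{Rings}
Throughout, let
$$
r=\tfrac34,\qquad \zeta=r-i\delta,\qquad v'=\zeta v\quad(v\in V),
$$
where $\delta\geq0$ is small.

\begin{definition}\label{def:K}
For each arc $u\to v$ put $w=u+iv$ and
$$
\alpha(u,v)=\{u',v,v',w,iu\},\qquad \beta(u,v)=\{u',v',w,w',iu\}.
$$
Let $\KK$ be the family of all these sets. The \emph{ring} of $O$ consists of the eight members
$$
\sigma_{2l}=\alpha(s,e_l)=\{s',e_l,e_l',e_{l+1},t\},\qquad
\sigma_{2l+1}=\beta(s,e_l)=\{s',e_l',e_{l+1},e_{l+1}',t\}.
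$$
\end{definition}

The group $\Gamma$ commutes with complex scalars. By Lemma~\ref{lem:group}, $\KK$ is therefore the union of the $\Gamma$-orbits of $\sigma_0$ and $\sigma_1$. In particular, its vertex set is $V\cup\zeta V$.

\begin{remark}\label{rem:toric}
The arrangement $\ZZ\subset\RR$ is a finitary affine oriented matroid in the sense of \cite{DK}. Its covectors are $X_x(l)=\operatorname{sign}(x-l)$ for $x\in\frac12\ZZ$, and its maximal chains are $X_m<X_{l+1/2}$ with $m\in\{l,l+1\}$. Given such a chain, assign the signs $+,X_m(l),X_m(l+1),-$ to $s,e_l,e_{l+1},t$. Then \eqref{eq:cell} produces $\sigma_{l+m}$. This rule is invariant under translation by $4\ZZ$. The eight simplices of a ring thus correspond to the eight edges of the circle obtained as the quotient of the order complex of the covector poset. Each of them shares a facet with a predecessor and with a successor.
\end{remark}

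\begin{proposition}\label{prop:shell}
Let $\delta=0$. The shell between $rQ$ and $Q$ has a polyhedral subdivision $\Sub$ whose maximal cells are the simplices of $\KK$, one pyramid over each facet of $Q$, and one pyramid over each facet of $rQ$.
\end{proposition}
\begin{proof}
Cut $O$ into the four tetrahedra $\{s,e_l,e_{l+1},t\}$, with vertices ordered as written. This is invariant under the stabilizer of $O$, so $\Gamma$ spreads it to a triangulation of $\partial Q$. The orders agree on common faces, because on edges of $Q$ they are given by the arcs. The staircase triangulations over these tetrahedra (see \S\ref{app:stair}) therefore fit together to a triangulation of the shell.

The staircase over $\{s,e_l,e_{l+1},t\}$ consists of
$$
\{s',s,e_l,e_{l+1},t\},\qquad \sigma_{2l},\qquad\sigma_{2l+1},\qquad\{s',e_l',e_{l+1}',t',t\}.
$$
As $l$ varies, the simplices of the first kind fill the pyramid over $O$ with apex $s'$. Those of the last kind fill the pyramid over $rO$ with apex $t$. Merge them into these pyramids, for every facet.
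\end{proof}

In particular, the members of $\KK$ are $4$-simplices for all small $\delta$.

\begin{remark}\label{rem:conjugate}
Complex conjugation preserves $V$ and carries the arcs to the reversed arcs. So it maps $\Sub$ to a second subdivision $\overline\Sub$ of the shell. For an arc $u\to v$, the segment $uv'$ is an edge of $\overline\Sub$, and it crosses the edge $u'v$ of $\alpha(u,v)$. Hence no $\alpha(u,v)$ is a cell of $\overline\Sub$.
\end{remark}

\section{The rings are shielded}\label{sec:check}

The goal of this section is to block points from the two simplices
$$
\alpha=\sigma_0=\{s',e,e',f,t\},\qquad\beta=\sigma_1=\{s',e',f,f',t\}.
$$

\subsection{Coordinates}
Write $p=\lambda_ss+\lambda_ee+\lambda_ff+\lambda_tt$ with real coefficients, and let $h$ be their sum. For $p=(x_0+ix_1,x_2+ix_3)$ we have
$$
\lambda_s=\tfrac12(x_0-x_1-x_2-x_3),\quad\lambda_e=x_2,\quad\lambda_f=x_3,\quad
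\lambda_t=\tfrac12(x_0+x_1-x_2-x_3),\quad h=x_0.
$$
On $V$ these five functions, and also $\lambda_s+\lambda_e$, take values in $\{-1,0,1\}$. The vertices of $O$ are the points of $V$ with $h=1$. Multiplication by $i$ is given by
\begin{equation}\label{eq:i}
is=t,\qquad ie=f-s,\qquad if=t-e,\qquad it=-s.
\end{equation}
Hence $s'=rs-\delta t$, $e'=re+\delta s-\delta f$ and $f'=rf+\delta e-\delta t$.

Let $(a_v)_{v\in\alpha}$ and $(b_v)_{v\in\beta}$ be the barycentric coordinates of $p$. Comparing coefficients gives
\begin{equation}\label{eq:exact}
\begin{aligned}
\lambda_s(p)&=ra_{s'}+\delta a_{e'}&&=rb_{s'}+\delta b_{e'},\\
\lambda_e(p)&=a_e+ra_{e'}&&=rb_{e'}+\delta b_{f'},\\
\lambda_f(p)&=a_f-\delta a_{e'}&&=b_f+rb_{f'}-\delta b_{e'},\\
\lambda_t(p)&=a_t-\delta a_{s'}&&=b_t-\delta b_{s'}-\delta b_{f'}.
\end{aligned}
\end{equation}
Barycentric coordinates sum to $1$, so at $\delta=0$ the solution is
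\begin{equation}\label{eq:zero}
\begin{aligned}
a_{s'}&=\tfrac43\lambda_s, & b_{s'}&=\tfrac43\lambda_s,\\
a_e&=\lambda_s+\lambda_e-3(1-h),\qquad & b_{e'}&=\tfrac43\lambda_e,\\
a_{e'}&=4(1-h)-\tfrac43\lambda_s, & b_f&=\lambda_s+\lambda_e+\lambda_f-3(1-h),\\
a_f&=\lambda_f, & b_{f'}&=4(1-h)-\tfrac43(\lambda_s+\lambda_e),\\
a_t&=\lambda_t, & b_t&=\lambda_t.
\end{aligned}
\end{equation}
All points below depend smoothly on $\delta$. So a coordinate differs by $O(\delta)$ from its value in \eqref{eq:zero}. If that value is zero, we use \eqref{eq:exact} to find the sign for small $\delta>0$.

\begin{lemma}\label{lem:rules}
A point $p$ is blocked from $\alpha$ under each of the conditions {\rm(A1)--(A4)}, and from $\beta$ under each of the conditions {\rm(B1)--(B4)}.
$$
\begin{array}{l|l|l}
 &\text{condition}&\text{blocking simplex}\\ \hline
\mathrm{(A1)}& a_e<0,\ p\neq f' & \sigma_1=\{s',e',f,f',t\}\\
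\mathrm{(A2)}& a_f<0,\ p\neq e_3' & \sigma_{-1}=\{s',e_3',e,e',t\}\\
\mathrm{(A3)}& a_t<0,\ p\neq (e-t)' & \beta(e-t,s)=\{(e-t)',s',e,e',f\}\\
\mathrm{(A4)}& a_{e'}<0,\ a_f<0 & \sigma_{-2}=\{s',e_3,e_3',e,t\}\\ \hline
\mathrm{(B1)}& b_{f'}<0,\ p\neq e & \sigma_0=\{s',e,e',f,t\}\\
\mathrm{(B2)}& b_{e'}<0,\ p\neq e_2 & \sigma_2=\{s',f,f',e_2,t\}\\
\mathrm{(B3)}& b_{s'}<0,\ p\neq ie & \alpha(e,f)=\{e',f,f',t,ie\}\\
\mathrm{(B4)}& b_{e'}<0,\ b_f<0 & \sigma_3=\{s',f',e_2,e_2',t\}
\end{array}
$$
\end{lemma}
\begin{proof}
Both $e\to f$ and $e-t=(-i,1)\to s$ are arcs. The vertex sets in the last column follow from Definition~\ref{def:K} and \eqref{eq:i}. In each row apply Lemma~\ref{lem:negative}, where $N$ consists of the vertices whose coordinates are assumed negative.
\end{proof}

\subsection{Points over the same facet}

\begin{lemma}\label{lem:near}
Let $\delta>0$ be small and let $w$ be a vertex of $O$. For $\sigma\in\{\alpha,\beta\}$, every $p\in\{w,w'\}\setminus\sigma$ is blocked from $\sigma$.
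\end{lemma}
\begin{proof}
There are seven points for each simplex. In the tables below, the second column follows from \eqref{eq:zero}, using $e_2=s+t-e$ and $e_3=s+t-f$. The equalities in the third column follow from \eqref{eq:exact}, using $\lambda_t(f')=\lambda_e(e_3')=-\delta$ and $\lambda_e(t')=0$.

For $\alpha$ we find:
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|l|l}
p&(a_{s'},a_e,a_{e'},a_f,a_t)\text{ at }\delta=0&\text{for small }\delta>0&\text{rule}\\ \hline
s&(\frac43,1,-\frac43,0,0)&a_f=\delta a_{e'}<0&\mathrm{(A2)}\\
t'&(0,-\frac34,1,0,\frac34)&a_e<0&\mathrm{(A1)}\\
f'&(0,-\frac34,1,\frac34,0)&a_t=-\delta(1-a_{s'})<0&\mathrm{(A3)}\\
e_2&(\frac43,0,-\frac43,0,1)&a_f=\delta a_{e'}<0&\mathrm{(A2)}\\
e_2'&(1,-\frac34,0,0,\frac34)&a_e<0&\mathrm{(A1)}\\
e_3&(\frac43,1,-\frac43,-1,1)&a_f<0&\mathrm{(A2)}\\
e_3'&(1,0,0,-\frac34,\frac34)&a_f<0,\ a_e+ra_{e'}=-\delta&\mathrm{(A1)}\text{ or }\mathrm{(A4)}
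\end{array}
$$
For $\beta$ we find:
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|l|l}
p&(b_{s'},b_{e'},b_f,b_{f'},b_t)\text{ at }\delta=0&\text{for small }\delta>0&\text{rule}\\ \hline
s&(\frac43,0,1,-\frac43,0)&b_{f'}<0&\mathrm{(B1)}\\
t'&(0,0,-\frac34,1,\frac34)&rb_{e'}=-\delta b_{f'}<0&\mathrm{(B2)}\\
e&(0,\frac43,1,-\frac43,0)&rb_{s'}=-\delta b_{e'}<0&\mathrm{(B3)}\\
e_2&(\frac43,-\frac43,0,0,1)&b_f+rb_{f'}=\delta b_{e'}<0&\mathrm{(B1)}\text{ or }\mathrm{(B4)}\\
e_2'&(1,-1,-\frac34,1,\frac34)&b_{e'}<0&\mathrm{(B2)}\\
e_3&(\frac43,0,0,-\frac43,1)&b_{f'}<0&\mathrm{(B1)}\\
e_3'&(1,0,-\frac34,0,\frac34)&rb_{e'}=-\delta(1+b_{f'})<0&\mathrm{(B2)}
\end{array}
$$
In the two rows that list two rules, a sum of two terms is negative. So one of the terms is negative, and this decides which rule applies.
\end{proof}

\subsection{The remaining points of the shell}

\begin{lemma}\label{lem:far}
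Let $\delta>0$ be small and let $w\in V\cup\{0\}$ satisfy $h(w)\leq0$. Then each $p\in\{w,\zeta w\}$ is blocked from $\alpha$ and from $\beta$.
\end{lemma}
\begin{proof}
At $\delta=0$ we have $h(p)\leq0$ and $\lambda_s(p)+\lambda_e(p)\leq1$. By \eqref{eq:zero} this gives $a_e\leq-2$ and $b_{f'}\geq\frac83$. So (A1) blocks $p$ from $\alpha$. For $\beta$ we distinguish three cases.
\begin{itemize}
\item[--] Let $\lambda_e(w)\leq0$. Since $\lambda_e(\zeta w)=r\lambda_e(w)+\delta\lambda_f(w)$, we have $\lambda_e(p)\leq\delta$. Then \eqref{eq:exact} gives $rb_{e'}\leq\delta(1-b_{f'})<0$, and (B2) applies.

\item[--] Let $\lambda_e(w)=1$ and $p\neq\zeta\cdot(0,1-i)$. Then $b_{e'}>0$ and $p\neq ie=(i,i)$. If $w$ is $(-1,1)$, $(i,1)$ or $(0,1+i)$, then $\lambda_s(w)=-1$ and so $\lambda_s(p)<0$. Otherwise $p$ is $(-i,1)$, $\zeta\cdot(-i,1)$ or $(0,1-i)$, and $\lambda_s(p)=0$. In all cases $rb_{s'}=\lambda_s(p)-\delta b_{e'}<0$, and (B3) applies.

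\item[--] Let $p=\zeta\cdot(0,1-i)$. By Remark~\ref{rem:open} it is enough to block $p$ at $\delta=0$. The cells $\alpha(e_3,e)$ and $\beta(e_3,e)$ of $\Sub$ lie on opposite sides of their common facet $\{e_3',e',t,ie_3\}$. From $(0,1-i)=e_3+ie_3-t$ we get
$$
\frac{p+e'+2r\,t}{2+2r}=\frac{e_3'+e'+r\,t+r\,ie_3}{2+2r}.
$$
The left side lies in $\conv(\beta\cup\{p\})$, and the right side lies in the relative interior of that facet. So the interior of $\conv(\beta\cup\{p\})$ meets the interior of one of the two cells. Both cells have the vertex $ie_3$, which is not in $\beta\cup\{p\}$.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{prop:shielded}
For all small $\delta>0$ the family $\KK$ is shielded in $V\cup\zeta V\cup\{0\}$.
\end{proposition}
\begin{proof}
The point set and $\KK$ are $\Gamma$-invariant, and every member of $\KK$ is an image of $\alpha$ or $\beta$. Now apply Lemmas~\ref{lem:near} and~\ref{lem:far}.
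\end{proof}

\subsection{Points of other shells}
The next lemma is needed only for the case $k\geq2$ of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:other}
Fix real numbers $\rho>0$ and $\varphi$ that satisfy one of the following:
\begin{itemize}
\item[(1)] $\rho\leq\frac18$, $\varphi\leq1$ and $\rho|\varphi|\leq1$;
\item[(2)] $\rho\geq4$ and $0<\varphi\leq2$.
\end{itemize}
Let $\mu=\rho(1-i\varphi\delta)+O(\delta^2)$. Then for small $\delta>0$ every point of $\mu V$ is blocked from every member of $\KK$.
\end{lemma}
\begin{proof}
By symmetry it is enough to consider $\alpha$ and $\beta$. Let $p=\mu w$ with $w\in V$. As $p\notin V\cup\zeta V$, by Lemma~\ref{lem:rules} it suffices to find one negative number among $a_e,a_f,a_t$ and one among $b_{s'},b_{e'},b_{f'}$.

In this proof $\lambda_s,\dots,\lambda_t,h$ without argument are evaluated at $w$, and we omit terms $O(\delta^2)$. By \eqref{eq:i},
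\begin{align*}
\lambda_s(p)&=\rho\lambda_s+\rho\varphi\delta(\lambda_t+\lambda_e),&
\lambda_e(p)&=\rho\lambda_e+\rho\varphi\delta\lambda_f,\\
\lambda_t(p)&=\rho\lambda_t-\rho\varphi\delta(\lambda_s+\lambda_f),&
\lambda_f(p)&=\rho\lambda_f-\rho\varphi\delta\lambda_e.
\end{align*}

\emph{Case (1).} At $\delta=0$, \eqref{eq:zero} gives $a_e<0$ and $b_{f'}>3$. This settles $\alpha$. If $\lambda_s<0$ or $\lambda_e<0$, then $b_{s'}<0$ or $b_{e'}<0$. If $\lambda_e=0$, then $rb_{e'}=\delta(\rho\varphi\lambda_f-b_{f'})<0$. The remaining $w$ are $e$, $(-i,1)$ and $(0,1-i)$. They have $\lambda_e=1$, $\lambda_s=0$ and $\lambda_t+\lambda_e\in\{0,1\}$, so
$$rb_{s'}=\delta\rho\big(\varphi(\lambda_t+\lambda_e)-\tfrac43\big)<0.$$

\emph{Case (2), the simplex $\alpha$.} At $\delta=0$ we have $a_e+a_f+a_t=4\rho h-3$, which settles $h\leq0$. If $w=e_3$, then $a_f<0$. If $w=f$, then $a_t=-\rho\varphi\delta<0$. If $w\in\{s,t,e,e_2\}$, then $\lambda_f=0$ and $\lambda_s\geq0$, so
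$$a_f=\delta(a_{e'}-\rho\varphi\lambda_e)\leq\delta\big(4(1-\rho)+2\rho\big)<0.$$

\emph{Case (2), the simplex $\beta$.} As in Case (1) we may assume $\lambda_s,\lambda_e\geq0$. If $h=1$, or if $h=0$ and $\lambda_s+\lambda_e=1$, then $b_{f'}<0$ by \eqref{eq:zero}. If $h=-1$, then $-w$ is a vertex of $O$, which forces $\lambda_s+\lambda_e\leq0$. So we are left with $\lambda_s=\lambda_e=0$ and $\lambda_f+\lambda_t=h\leq0$. Here $b_{f'}\geq4$ at $\delta=0$. If $\lambda_f\leq0$, then $rb_{e'}=\delta(\rho\varphi\lambda_f-b_{f'})<0$. Otherwise $\lambda_t<0$, and $rb_{s'}=\delta\rho\varphi\lambda_t<0$.
\end{proof}

\section{Disconnected flip graphs}\label{sec:main}

\subsection{Perturbing a subdivision}
The subdivision $\Sub$ was built at $\delta=0$. We now show that its simplices extend to a triangulation after the points are moved.

\begin{lemma}\label{lem:perturb}
Let $A\subset\RR^d$ be finite and let $\mathscr P$ be a polyhedral subdivision of $\conv A$ with vertices in $A$. Assume the following.
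\begin{itemize}
\item[(1)] Every maximal cell has at most one facet that is not a simplex.
\item[(2)] Every facet of a maximal cell is either a simplex shared with another maximal cell, or a facet of $\conv A$ containing no points of $A$ besides its vertices.
\end{itemize}
Then every $\widetilde A$ in general position and close enough to $A$ has a triangulation that contains all $d$-simplices of $\mathscr P$, and in which each other simplex is spanned by vertices of one non-simplex cell of $\mathscr P$.
\end{lemma}
\begin{proof}
For a maximal cell $C$ let $\widetilde C$ be the convex hull of its displaced vertices. A simplex facet of $C$ remains a facet of $\widetilde C$, and two cells sharing it remain on opposite sides.

Conversely, consider a facet of $\widetilde C$. By compactness its hyperplane is close to a supporting hyperplane of $C$ through the corresponding $d$ vertices. By (1), faces of $C$ of codimension at least two are simplices, and so have fewer than $d$ vertices. Thus this supporting hyperplane defines a facet $F$ of $C$. If $F$ is shared with another cell, our facet is the displaced copy of $F$. Otherwise, by (2), all points of $A$ other than the vertices of $F$ lie strictly on its inner side. In that case our facet lies on the boundary of $\conv\widetilde A$.

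Now triangulate each $\widetilde C$ using its vertices. By general position no facet of $\widetilde C$ is subdivided. A generic point near the barycenter of a cell is covered exactly once. So the criterion of \S\ref{app:criterion} applies.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For all $d\geq4$ and $k\geq1$ there is a set of $48k+2(d-4)$ points in general position in $\RR^d$ whose flip graph has at least $2^k$ connected components. In particular, there are $48$ points in general position in $\RR^4$ with a disconnected flip graph.
\end{theorem}
\begin{proof}
We construct a set $A$ of this size in general position, with $0\notin A$ in the interior of $\conv A$, together with
\begin{itemize}
\item[(a)] families $\KK_1,\dots,\KK_k$ with vertices in $A$, each shielded in $A\cup\{0\}$;
\item[(b)] for every $J\subseteq\{1,\dots,k\}$, a triangulation $\TT_J$ of $A$ that contains $\KK_j$ if and only if $j\in J$.
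\end{itemize}
By Lemma~\ref{lem:invariant} the $2^k$ triangulations $\TT_J$ then lie in different components.

\medskip\noindent\emph{The points for $d=4$.} For $\varepsilon\geq0$ and $1\leq j\leq k$ put
$$
\delta_j=2^{-j}\varepsilon,\qquad\zeta_j=r-i\delta_j,\qquad\mu_j=16^j(1+2i\delta_j),\qquad
A_\varepsilon=\bigcup_{j=1}^k\mu_j(V\cup\zeta_jV).
$$
Let $\KK_j$ be the family $\KK$ for $\delta=\delta_j$, multiplied by $\mu_j$.

Fix $j$, divide all points by $\mu_j$, and write $\delta=\delta_j$. For $l\neq j$ the two layers with index $l$ take the form $\mu V$ of Lemma~\ref{lem:other}, with
$$
(\rho,\varphi)=\big(16^{l-j},\,2-2\cdot2^{j-l}\big)\quad\text{and}\quad
(\rho,\varphi)=\big(\tfrac34\cdot16^{l-j},\,2-\tfrac23\cdot2^{j-l}\big).
$$
Condition (1) of that lemma holds if $l<j$, and condition (2) holds if $l>j$. Together with Proposition~\ref{prop:shielded}, this shows that every $\KK_j$ is shielded in $A_\varepsilon\cup\{0\}$ for all small $\varepsilon>0$.

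\medskip\noindent\emph{The triangulations for $d=4$.} The set $A_0$ consists of the vertices of $2k$ concentric dilates of $Q$. Fix a triangulation $\Delta$ of $Q$ with vertex set $V$, and a total order on $V$. Given $J$, subdivide $\conv A_0$ as follows.
\begin{itemize}
\item[--] In the innermost dilate use $\Delta$.
\item[--] Between $16^jQ$ and $16^{j+1}rQ$ use the staircases over the boundary tetrahedra of $\Delta$, for the fixed order.
\item[--] Between $16^jrQ$ and $16^jQ$ use a dilate of $\Sub$ if $j\in J$, and of $\overline\Sub$ otherwise.
\item[--] Triangulate every pyramid, except the $24$ outermost ones, as the cone over the triangulation that $\Delta$ induces on its base.
\end{itemize}
The result satisfies the hypotheses of Lemma~\ref{lem:perturb}.

Choose $\varepsilon>0$ small, and then choose $A$ in general position and sufficiently close to $A_\varepsilon$. Then (a) holds by Remark~\ref{rem:open}. Lemma~\ref{lem:perturb} gives a triangulation $\TT_J$ of $A$ that contains $\KK_j$ for all $j\in J$. For $j\notin J$ it contains no simplex $\alpha(u,v)$ of $\KK_j$. Indeed, such a simplex has at least two vertices on each of two layers, so it is not spanned by vertices of a pyramid, and it is not a cell of $\overline\Sub$ by Remark~\ref{rem:conjugate}. This proves (b).

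\medskip\noindent\emph{From $d$ to $d+1$.} Place $A$ in $\RR^d\times\{0\}$ and add the two points $n^\pm=(0,\pm1)$. Replace $\TT_J$ by $\{\sigma\cup\{n^\pm\}\mid\sigma\in\TT_J\}$, which triangulates the bipyramid over $\conv A$. Replace $\KK_j$ by $\{\sigma\cup\{n^+\}\mid\sigma\in\KK_j\}$.

If $\tau$ blocks $p\in A\cup\{0\}$ from $\sigma$, then $\tau\cup\{n^+\}$ blocks $p$ from $\sigma\cup\{n^+\}$. If $\tau$ blocks $0$ from $\sigma$, then $\tau\cup\{n^+\}$ also blocks $n^-$, because $0$ lies on the segment $n^+n^-$. So (a) and (b) hold again. They persist under a small perturbation to general position, by Remark~\ref{rem:open} and Lemma~\ref{lem:perturb}.
\end{proof}

\begin{remark}
Every $\TT_J$ uses all points of $A$. So the theorem also holds in the setting where all points must be used and flips may not insert or delete a vertex.
\end{remark}

\begin{corollary}
There is a triangulation of $48$ points in general position in $\RR^4$ from which no sequence of flips leads to a regular triangulation.
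\end{corollary}
\begin{proof}
Take $\TT_{\{1\}}$ for $k=1$. The family $\KK_1$ has a vertex in the interior of $\conv A$. Lifting this point high enough gives a regular triangulation that omits it. By Lemma~\ref{lem:invariant} that triangulation lies in another component, and this component contains all regular triangulations (see \S\ref{app:flips}).
\end{proof}

\subsection{Posets of subdivisions}
Regard the cells of a subdivision of $A$ as subsets of $A$, as in \cite{DRS}, and call the subdivision \emph{proper} if $A$ is not a cell. The generalized Baues problem \cite{BKS} asks, in this setting, whether the refinement poset of proper subdivisions has the homotopy type of a sphere of dimension $|A|-d-2$. The passage from flips to this poset for points in general position follows Santos \cite{S06}.

\begin{corollary}\label{cor:baues}
There is a set of at most $48$ points in general position in $\RR^4$ whose flip graph and poset of proper subdivisions are both disconnected. The generalized Baues problem has a negative answer for this set.
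\end{corollary}
\begin{proof}
Among the full-dimensional subsets of our $48$ points, choose a minimal one $B$ with disconnected flip graph. Consider a proper subdivision of $B$. By general position its cells can be triangulated independently, and a flip inside a cell is a flip of $B$. By minimality each cell has a connected flip graph. So all triangulations refining this subdivision lie in one component.

Comparable subdivisions have a common refining triangulation, and hence determine the same component. Every component occurs, so the poset is disconnected. Finally, $|B|\geq7$, so the sphere of dimension $|B|-6$ is connected.
\end{proof}

\section{Open questions}\label{sec:open}

\subsection{Dimension three}
In our orientation each arc $u\to w$ is the shortcut of a path $u\to v\to w$ around a triangle of $Q$. A triangle has at most one such shortcut, and a triangulated $2$-sphere has more edges than triangles. So the construction has no direct analogue one dimension lower.
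\begin{enumerate}[label=(Q\arabic*)]
\item Is the flip graph of every point set in $\RR^3$ connected? Can a triangulation in $\RR^3$ contain a nonempty shielded family?
\end{enumerate}

\subsection{Other configurations in dimension four}
Half of our $48$ points are interior, and we control only the simplices in the rings.
\begin{enumerate}[resume,label=(Q\arabic*)]
\item Is there a $4$-polytope whose vertex set has a disconnected flip graph?
\item Can a flip graph in dimension four have an isolated vertex without being a single vertex?
\end{enumerate}

\appendix
\section{Appendix}

\subsection{Triangulations and flips}\label{app:flips}
We follow \cite{DRS}. Let $A\subset\RR^d$ be finite and full-dimensional. A \emph{triangulation} of $A$ is a family of $d$-simplices with vertices in $A$ that cover $\conv A$ and intersect in common faces. It need not use all points. The set $A$ is in \emph{general position} if no $d+1$ of its points lie in a hyperplane.

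In that case every $Z\subseteq A$ with $d+2$ elements has exactly two triangulations. If a triangulation of $A$ contains one of them, replacing it by the other is the \emph{flip supported on $Z$}. The \emph{flip graph} has the triangulations as vertices and the flips as edges.

A triangulation is \emph{regular} if it is the projection of the lower convex hull of a lift of $A$ to $\RR^{d+1}$. All regular triangulations lie in one component of the flip graph \cite[Chapter~7]{GKZ}.

\subsection{Recognizing triangulations}\label{app:criterion}
A family of $d$-simplices with vertices in $A$ is a triangulation of $A$ if the following two conditions hold \cite[\S4.5]{DRS}.
\begin{itemize}
\item[(1)] Every facet of a member either lies on the boundary of $\conv A$, or is a facet of exactly one other member, which lies on its other side.
\item[(2)] Some point that lies on none of the facet hyperplanes is covered by exactly one member.
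\end{itemize}

\subsection{Staircases}\label{app:stair}
Let $v_1,\dots,v_m$ be linearly independent, let $0<c<1$ and put $v_j'=cv_j$. The convex hull of these $2m$ points is projectively equivalent to a prism over a simplex. The simplices $\{v_1',\dots,v_j',v_j,\dots,v_m\}$ for $1\leq j\leq m$ form its \emph{staircase triangulation}. Over each face of $\{v_1,\dots,v_m\}$ it restricts to the staircase triangulation for the induced order \cite[\S6.2]{DRS}.

\subsection{The $24$-cell}\label{app:24}
The $24$-cell is the convex hull of the coordinate permutations of $(\pm1,\pm1,0,0)$. It has $24$ vertices, $96$ edges, $96$ triangles and $24$ octahedral facets. Two vertices are adjacent exactly when their scalar product is $1$ \cite{Cox}.

\end{document}
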